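\documentclass[a4paper]{article}

\usepackage{latexsym}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage[colorlinks=false]{hyperref}

\renewcommand{\phi}{\varphi}
\newcommand{\cA}{{\cal A}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cW}{{\cal W}}
\newcommand{\abb}[1]{{\sc \lowercase{#1}}}
\newcommand{\TC}{\mathrm{TC}}
\newcommand{\gate}{\mathrm{gate}}
\newcommand{\row}{\mathrm{row}}
\newcommand{\nil}{\mathrm{nil}}
\newcommand{\dn}{\mathrel{\downarrow}}
\newcommand{\up}{\mathrel{\uparrow}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newenvironment{proof}{\noindent{\bf Proof. }}{\ \hfill$\Box$\par\medskip}
\newcommand{\smallpar}[1]{\smallskip\noindent {\bf #1.}}

\begin{document}

\title{Tree-Walking Automata with Visible Pebbles \\
       Are Not Closed under Complement}
\author{Claude}
\date{Autonomous unpublished manuscript}
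\maketitle

\begin{abstract}
We present a tree language that is accepted by a nondeterministic
tree-walking automaton without pebbles, whereas its complement is not
accepted by any nondeterministic tree-walking automaton with nested
visible pebbles, whatever their number. Thus, pebble tree automata are
not closed under complement, and on trees first-order logic with
positive monadic transitive closure is weaker than first-order logic with
arbitrary monadic transitive closure. More generally, every additional
level of negation increases the expressive power of that logic.
\end{abstract}

\tableofcontents

\section{Introduction}

The pebble tree automaton of Engelfriet and Hoogeboom~\cite{jewels}
is a nondeterministic finite-state device that walks on a tree and marks
nodes with a bounded number of pebbles, whose life times are nested.
It is the navigational part of the XML transducer of Milo, Suciu, and
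Vianu~\cite{MSV}. Following Engelfriet, Hoogeboom, and
Samwel~\cite{EHS} we call its pebbles \emph{visible} and abbreviate it by
\abb{v-pta}; the automaton without pebbles is abbreviated by \abb{ta}.
It is shown in~\cite{EHS} that an additional unbounded supply of
\emph{invisible} pebbles makes the model robust. The resulting automata
accept exactly the regular tree languages, and they can test whether or
not another automaton has a successful computation. In particular they
can handle negation, which is needed for the filters of XPath.

Whether visible pebbles suffice for negation has been open for some twenty
years, see~\cite{MSS,BSSS,EH,Boj,CatSeg}. Deterministic \abb{v-pta}'s are
closed under complement~\cite{MSS,EH}. Nondeterministic ones accept exactly
the tree languages definable in first-order logic with \emph{positive}
occurrences of monadic transitive closure~\cite{EH}. Hence the question is
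whether the theorem of Immerman and Szelepcs\'enyi~\cite{Imm,Sze} holds on
trees for the transitive closure of relations between nodes, rather than
between tuples of nodes. It does on strings, where \abb{v-pta}'s accept the
regular languages. On unordered graphs negation cannot be
eliminated~\cite{GraMcC}, but an automaton on a tree has a linear order
of the nodes at its disposal. The closest earlier result is that of
Martynova and Okhotin~\cite{MarOkh}, who proved that \abb{ta}'s are not
closed under complement. Their language is, however, accepted by a
deterministic automaton with one pebble. It is also known that neither
\abb{v-pta}'s~\cite{BSSS} nor the full logic~\cite{CatSeg} capture all
regular tree languages, which does not separate the two.

We answer the question in the negative. There is a \abb{ta} such that the
complement of its language is not accepted by any \abb{v-pta}
(Theorem~\ref{thm:complement}). Thus, no number of visible pebbles can
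replace a single negated look-ahead test, not even a test by an automaton
without pebbles. In fact, negation gives rise to an infinite hierarchy in
monadic transitive closure logic on trees over a fixed alphabet
(Theorem~\ref{thm:hierarchy}).

The language consists of the true expressions that are built from one
kind of monotone boolean gate, viz.
\[
\bigvee_{i}\;\Bigl( (x_{i,0}\wedge y_i)\;\vee\;
   \bigvee_{j=1}^{k}\, \bigl(x_{i,j}\wedge (y_i\vee w_j)\bigr)\Bigr),
\]
where the number $k$ of columns is fixed and the number of rows $i$ is
arbitrary. A \abb{ta} verifies truth by guessing an entry $x_{i,j}$ and
then its row or its column. We show that for every positive sentence there
are a false and a true expression such that the sentence holds for the
latter if it holds for the former. The expressions are constructed for one
transitive closure operator after the other, which reduces the problem to
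a tree-walking automaton with monotone tests
(Proposition~\ref{prop:key}).

Such an automaton has, in a suitable normal form, a certain number $N$ of
independent ways to check that an expression is false. We call them wires.
A gate needs $N$ wires, and each of its arguments offers only $N$. From
this we derive that for each column the automaton makes at least $N/72$
separate passes over the rows. Each of these passes inspects the
arguments $y_i$, which are shared by all columns. For $k=145$ that is
possible only if $N=0$.

The use of idempotent contexts to bring a tree-walking automaton into
normal form, and the observation that it then behaves like a depth-first
traversal, are due to Boja\'nczyk and Colcombet~\cite{BC06,BC08}.
The construction of trees level by level follows~\cite{BSSS,CatSeg}, with
inequalities in place of equivalences. Independence of wires is the fooling
set condition of~\cite{Bir}.

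\section{Preliminaries}\label{sec:prelim}

\smallpar{Orders and semigroups}
We write $[m,n]$ for $\{m,\dots,n\}$. The \emph{height} of an element of a
finite partially ordered set (poset) is the length of a longest chain
strictly below it. Automorphisms preserve heights, and comparable elements
of the same height are equal. The minimal ideal of a finite semigroup $S$
contains an idempotent, and for every such idempotent $e$ the set $eSe$ is
a group with identity~$e$.

\smallpar{Trees and logic}
Trees are finite, ordered, and ranked. A \emph{context} $C$ is a tree with
one hole $\Box$ at a leaf. By $C(t)$ and $CC'$ we denote the result of
substituting the tree $t$ or the context $C'$ for the hole.

The atomic formulas express that a node has a given label, that it is the
first or the last node in pre-order, and that one node is equal to, the
$i$-th child of, a descendant of, or the pre-order successor of another.
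The formula $[\TC_{x,y}\,\phi](u,v)$ says that $(u,v)$ is in the
transitive-reflexive closure of the relation between the nodes $x$ and $y$
defined by $\phi$, which may have other free variables. Let $\TC_0$ be the
set of atomic formulas, and let $\TC_{d+1}$ be the closure of the formulas
in $\TC_d$ and their negations under $\wedge$, $\vee$, $\exists$,
$\forall$, and $\TC$. Thus, $\TC_1$ is first-order logic with positive
monadic transitive closure. We may omit $\forall$ from this definition,
because $\forall z\,\phi(z)$ says that one can step from the first to the
last node in pre-order through nodes that satisfy~$\phi$.

For the definition of the \abb{ta} and the \abb{v-pta} see~\cite{EHS}.
Recall that they can test the label and the child number of the current
node. The only fact about pebbles that we need is the following.

\begin{proposition}[\cite{EH}]\label{prop:logic}
Every tree language accepted by a \abb{v-pta} is definable by a sentence
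in $\TC_1$. This also holds if pebbles can be lifted from a distance.
\end{proposition}

\section{Expressions}\label{sec:expr}

Let $k=145$. The alphabet $\Sigma$ consists of $0$, $1$, and $\nil$ of
rank~0, $\oplus$ of rank~2, $\gate$ of rank $k+1$, and $\row$ of rank
$k+3$. Certain trees over $\Sigma$ are called \emph{expressions}, and each
of them is true or false. The expression $0$ is false and $1$ is true.
A \emph{gate} is a tree
\[
\gate(w_1,\dots,w_k,\ell) \qquad\text{with}\qquad
\ell ::= \nil \mid \row(y,x_0,x_1,\dots,x_k,\ell),
\]
where the $w_j$, and the $y$ and $x_j$ of each row, are expressions. It is
true if it has a row with a true $x_j$ such that the $y$ of that row is
true, or $j\geq 1$ and $w_j$ is true. We write $t\vee t'$ for
$\gate(0,\dots,0,\row(1,t,t',0,\dots,0,\nil))$, which is indeed the
disjunction of $t$ and $t'$.

The symbol $\oplus$ is only needed for the hierarchy. A \emph{sum} of
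expressions $t_1,\dots,t_m$ is the tree
$\oplus(t_1,\oplus(t_2,\dots\oplus(t_m,0)\cdots))$. It is true if an odd
number of the $t_i$ is true. Let $E_1$ be the set of expressions built
from $0$ and $1$ by gates, and let $E_{d+1}$ be the set of those built by
gates from $0$, $1$, and sums of elements of~$E_d$.

\begin{lemma}\label{lem:upper}
The set of true expressions in $E_1$ is accepted by a \abb{ta}. For every
$d\geq 1$ there is a formula $\mathrm{true}_d(v)$ in $\TC_d$ which, if the
subtree at $v$ is in $E_d$, holds if and only if that subtree is true.
\end{lemma}

\begin{proof}
The automaton checks by a depth-first traversal that the input is
in~$E_1$, and then verifies the root. A leaf is verified if its label is
$1$. To verify a gate, the automaton walks to some $x_j$ in some row and
verifies it. When that is done it learns $j$ from the child number. It then
either verifies the $y$ of this row or, if $j\geq 1$, walks up to the
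nearest $\gate$ and verifies $w_j$. When it has verified a $y$ or a $w_j$
it walks up to the nearest $\gate$, which is then verified. Since the next
action is always determined by the position of the verified node, finitely
many states suffice.

By Kleene's construction the computations of such an automaton between
two given states are described by a regular expression over its steps, and
hence by a formula that is built from these steps with $\vee$, $\wedge$,
$\exists$, and $\TC$. This gives $\mathrm{true}_1$. A sum over $E_d$ is
evaluated by walking down its spine and testing $\mathrm{true}_d$ or
$\neg\,\mathrm{true}_d$ at each summand, which is expressible in
$\TC_{d+1}$. Using that formula to verify the sums in the above automaton,
we obtain $\mathrm{true}_{d+1}$.
\end{proof}

\section{Monotone Automata}\label{sec:monotone}

Intuitively, a transitive closure operator is a \abb{ta} that uses its
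subformulas as tests. If they occur positively, then the automaton can only
gain from more tests being true. In this section we formalize that, and we
derive our theorems from one proposition about such automata.

\smallpar{Automata}
An \emph{ordered algebra} is a finite poset $B$ with a monotone operation
$B^m\to B$ for every symbol of rank $m$. The value $\tau(t)\in B$ of a tree
$t$ is called its \emph{type}, and the type of a node is that of its
subtree. A \emph{monotone automaton} $\cA$ consists of an ordered algebra
$B$, a finite set $Q$ of states, a finite poset $\Theta$ of \emph{views},
and for every symbol $\sigma$ of rank $m$:
\begin{itemize}
\item a monotone mapping $\sigma_i:\Theta\times B^{m-1}\to\Theta$ for every
$i\in[1,m]$, and
\item a set of moves
$R_\sigma(\theta,b_1,\dots,b_m)\subseteq (Q\times[0,m])^2$ that depends
monotonically on $\theta\in\Theta$ and $b_1,\dots,b_m\in B$.
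\end{itemize}
Given a view for the root of a tree, all nodes obtain a view: that of the
$i$-th child of a node with label $\sigma$ is computed by $\sigma_i$ from
the view of the node and the types of the other children.

Every node, including the root, has an edge above it, which is its
edge~$0$. Its edge $i$ leads to its $i$-th child. A configuration consists
of an edge, a direction, and a state. Consider a node with label $\sigma$,
view $\theta$, and children of types $b_1,\dots,b_m$. A move
$((p,i),(q,i'))\in R_\sigma(\theta,b_1,\dots,b_m)$ allows the automaton,
having arrived over edge $i$ in state $p$, to leave over edge $i'$ in state
$q$. A \emph{walk} is a sequence of consecutive moves. An \emph{excursion}
on a subtree is a walk that starts by going down the edge above it, in some
state $p$, and ends the first time it goes up that edge, in some state $q$.
It \emph{realizes} the pair $(p,q)$. By $\beta_\theta(t)$ we denote the set
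of pairs realized by excursions on $t$ when its root has view~$\theta$.

Suppose that we increase the view of the root, or replace some subtrees by
trees of a larger or equal type. Then no type or view outside these
subtrees, or at their roots, decreases, and so all moves outside them
remain possible. We call this \emph{monotonicity}. In particular,
$\beta_\theta(t)$ is monotone in $\theta$.

\begin{proposition}\label{prop:key}
Let $\cA$ be a monotone automaton over $\Sigma$ and let $d\geq 1$. If there
are a false $t_0\in E_d$ and a true $t_1\in E_d$ with
$\tau(t_0)\leq\tau(t_1)$, then there are such expressions that additionally
satisfy $\beta_\theta(t_0)\subseteq\beta_\theta(t_1)$ for every
$\theta\in\Theta$.
\end{proposition}

The proof is given in Sections~\ref{sec:wires}--\ref{sec:count}.

\smallpar{From formulas to automata}
Values for a finite set $X$ of variables are represented by marks, i.e., by
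a tree over $\Sigma\times 2^X$. Trees over $\Sigma$ are identified with
unmarked trees. A \emph{recognizer} of a formula $\phi$ with free variables
in $X$ is an ordered algebra over $\Sigma\times 2^X$ with an upward closed
subset $F$, such that a properly marked tree satisfies $\phi$ if and only
if its type is in $F$.

\begin{lemma}\label{lem:recognizers}
Let $d\geq 1$. For finitely many formulas in $\TC_d$ there are recognizers,
a false $t_0\in E_d$, and a true $t_1\in E_d$, such that
$\tau(t_0)\leq\tau(t_1)$ in each of the recognizers.
\end{lemma}

\begin{proof}
We use induction on $d$. First consider the relevant formulas of
$\TC_{d-1}$. We claim that they have recognizers in which some false and
some true expression of $E_d$ have the \emph{same} type. For $d=1$ that is
clear, because an atomic formula has a recognizer in which all unmarked
trees have the same type. For $d>1$ take $t_0,t_1\in E_{d-1}$ from the
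induction hypothesis, and let $s_i$ be the sum of $i$ copies of $t_1$
followed by $m-i$ copies of $t_0$. The types of $s_0,\dots,s_m$ in the
product of the recognizers form an ascending chain. So for large $m$ some
$s_i$ and $s_{i+1}$ have the same type, which proves the claim. After
replacing the orders by equality, we have recognizers for these formulas as
well as their negations.

We now treat the remaining subformulas one by one, maintaining
$\tau(t_0)\leq\tau(t_1)$ in all recognizers constructed so far. For
$\wedge$ and $\vee$ we take products. Consider
$\psi=[\TC_{x,y}\,\phi](u,v)$ with free variables in $X$, and let $B,F$ be
the recognizer of $\phi$. We define a monotone automaton on trees marked
with $X$. Its views are the upward closed subsets of $B$, ordered by
inclusion. If a node has view~$\theta$, then the view of a child consists
of those types of that child that would give the node a type in $\theta$.
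Let the root have view $F$. Then $\phi$ holds for two nodes if and only if
the subtree at their least common ancestor, with $x$ and $y$ marked, has a
type in the view of that ancestor.

The automaton verifies this while walking from $x$ to $y$. On the way up it
keeps in its state a lower bound for the type of the current subtree with
$x$ marked. At the ancestor it guesses a lower bound for the type of the
child that contains $y$ (if any), and checks that the resulting type is in
the view. On the way down it justifies each guess by the next one, until it
arrives at $y$. All these conditions are monotone. The automaton starts in
a state $q_0$, walks to $u$, performs any number of such steps, checks that
it is at $v$, and leaves the tree in a state~$q_\infty$. So $t$ satisfies
$\psi$ if and only if $(q_0,q_\infty)\in\beta_F(t)$. For
$\psi=\exists x\,\phi$ the automaton just walks to some node and checks
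that its subtree, with $x$ marked at that node, has a type in the view.

In both cases the tuples $(\tau(t),(\beta_\theta(t))_{\theta\in\Theta})$,
ordered componentwise, form a recognizer of $\psi$. Indeed, the tuple of a
tree is determined by the label of its root and the tuples of its direct
subtrees, and by monotonicity it depends monotonically on them. Finally,
restrict the automaton to unmarked trees, add all earlier recognizers as
idle components to its algebra, and apply Proposition~\ref{prop:key} to
obtain the new $t_0$ and $t_1$.
\end{proof}

By Lemma~\ref{lem:recognizers}, a sentence of $\TC_d$ that holds for all
false expressions in $E_d$ also holds for a true one. Together with
Lemma~\ref{lem:upper} and Proposition~\ref{prop:logic}, that gives our two
results.

\begin{theorem}\label{thm:complement}
There is a tree language that is accepted by a \abb{ta} and of which the
complement is not accepted by any \abb{v-pta}. Hence \abb{v-pta}'s are not
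closed under complement, neither with a fixed nor with an arbitrary number
of pebbles.
\end{theorem}

\begin{theorem}\label{thm:hierarchy}
For every $d\geq 1$, the class of tree languages over $\Sigma$ definable in
$\TC_d$ is not closed under complement, and is properly included in the
class of those definable in $\TC_{d+1}$.
\end{theorem}

\section{Wires}\label{sec:wires}

From now on $\cA$ and $d$ are fixed, and all expressions are in $E_d$. In
this section we decompose the behaviour of $\cA$ on false expressions into
elementary parts.

\smallpar{Padding}
Two trees are \emph{equivalent}, denoted by $\equiv$, if they have the same
type and the same $\beta_\theta$ for every $\theta$. A context maps the
type of its hole to that of its root, and the view of its root to that of
its hole. Two contexts are equivalent if these mappings are the same and
if, for every type of the hole and view of the root, they allow walks
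between the same configurations on their two outer edges. This is a
congruence of finite index. When part of a tree is replaced by an
equivalent part, every walk can be adapted without changing it elsewhere.

A context $C$ is \emph{critical} if all proper ancestors of its hole have
label $\gate$ or $\row$, $C(0)$ is a false expression, and $C(1)$ is a true
one. Then $C(t)$ has the truth value of $t$ for every expression $t$.
Modulo $\equiv$ the critical contexts form a finite semigroup. We fix a
critical context $J$ that is an idempotent of its minimal ideal. The
contexts $JCJ$, with $C$ critical, form a group $\cG$ modulo $\equiv$. Let
$B_J$ and $\Theta_J$ be the sets of types and views fixed by $J$. Every
$C\in\cG$ induces automorphisms of these posets. An expression $t$ is
\emph{padded} if $J(t)\equiv t$.

A \emph{signal} is an element of $B_J\times\Theta_J\times Q$. We use it to
describe a state on an edge together with the type and the view of the node
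below that edge. Thus, for padded $t$, the sets $\beta_\theta(t)$ with
$\theta\in\Theta_J$ form one set $\beta(t)$ of pairs of signals. When a
walk or a pair is transferred to a tree with larger types or views, only
the states are kept.

A pair of signals is \emph{blind} if it is realized by a walk in $J$ that
does not reach the hole. Such a pair is realized on every padded expression
of at least that type. An excursion on a padded expression is a \emph{call}
if its pair is not blind. We often identify a call with its pair. For
$C\in\cG$ we write $p\dn_C p'$ if some walk enters $C$ at the root with
signal $p$ and arrives at the hole with signal $p'$, where blind excursions
at the hole are allowed on the way. Dually, $q'\up_C q$ refers to a walk
from the hole to the root. The subscript $J$ is omitted.

From the signals with $p\dn p$ we choose one in each class of mutually
related ones, and we call these \emph{entries}. They are ordered by
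$p\geq p'$ if $p\dn p'$. Dually we choose \emph{exits}, ordered by
$q\geq q'$ if $q'\up q$. Transitivity follows from part~(2) of the next
lemma.

\begin{lemma}\label{lem:group}
Let $C,C'\in\cG$ and let $t$ be padded.
\begin{enumerate}
\item[$(1)$] An excursion on $C(t)$ without calls on $t$ is blind.
\item[$(2)$] $p\dn_{CC'}p''$ if and only if $p\dn_C p'\dn_{C'}p''$ for some
$p'$, and dually.
\item[$(3)$] There are automorphisms of the posets of entries and of exits,
both denoted $\phi_C$, such that $p\dn_C p'$ if and only if
$\phi_C(p)\geq p'$, and $q'\up_C q$ if and only if $\phi_C(q)\geq q'$.
The inverse of $\phi_C$ is $\phi_{C^{-1}}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The excursion can be performed without reaching the hole in
$CJ\equiv C$, and hence in $CC^{-1}\equiv J$.

(2) Cut the walk where it enters $C'$ from above for the last time. The
earlier excursions into $C'$ are blind by~(1). Conversely, blind excursions
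can be performed in $C'\equiv JC'$.

(3) For an entry $p$ there is, by~(2), a signal $p^*$ with
$p\dn_C p^*\dn_{C^{-1}}p$. Then $p^*\dn p^*$, and $p\dn_C p'$ if and only
if $p^*\dn p'$. Let $\phi_C(p)$ be the entry chosen for~$p^*$. By~(2) this
mapping is monotone and has inverse $\phi_{C^{-1}}$. Exits are dual.
\end{proof}

Let $t$ be padded and false. Order the pairs in $\beta(t)$ that consist of
an entry and an exit componentwise. A \emph{wire} of $t$ is a minimal such
pair that is not blind.

\begin{lemma}\label{lem:wires}
Let $t$ be padded and false, and let $C\in\cG$.
\begin{enumerate}
\item[$(1)$] $\phi_C$ maps the wires of $C(t)$ bijectively to those of $t$.
\item[$(2)$] Every pair in $\beta(t)$ is realized by a walk on $J(t)$ of
which all calls on $t$ are wires. For a pair of an entry and an exit at
most one call is needed, which is the pair itself if that is a wire.
\item[$(3)$] Let a walk on $C(t)$ realize a wire $(p,q)$, and let all its
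calls on $t$ be wires. Then there is at least one such call, the first has
entry $\phi_C(p)$, and the last has exit $\phi_C(q)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $(\phi_C(p),\phi_C(q))$ is in $\beta(t)$, then $(p,q)$ is in
$\beta(C(t))$, and if the former is blind then so is the latter. The
converses follow by considering $C^{-1}$.

(2) First let the pair $(p,q)$ satisfy $p\dn p$ and $q\up q$. There is a
minimal pair $(p',q')\in\beta(t)$ of an entry and an exit with $p\dn p'$
and $q'\up q$. It is blind or a wire, and so at most one call is needed.
For an arbitrary pair, let $m$ be the least number of calls on $t$ in a
walk on $J(t)$ that realizes it, and take such a walk on $J^n(t)$. On each
edge between two copies of $J$ it makes at least $m$ calls, by the choice
of $m$, and each of them contains a call on $t$. Hence there are exactly
$m$, and each contains exactly one call on every lower such edge. For large
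$n$, two of these edges carry the same sequence of calls. Each call $(p,q)$
of that sequence satisfies $p\dn p$ and $q\up q$, and we apply the first
case to it.

(3) There is a call by Lemma~\ref{lem:group}(1). If $p_1$ is the entry of
the first, then $\phi_C(p)\geq p_1$. Let $p'=\phi_C^{-1}(p_1)$. Then
$p\geq p'$ and $p'\dn_C p_1$, and continuing with the given walk we obtain
$(p',q)\in\beta(C(t))$. By minimality $p'=p$. The exit is dual.
\end{proof}

Consider the wires of all padded false expressions as the edges of a
bipartite graph on the entries and exits that occur in them. Its connected
components are called \emph{families}. All signals of a family have the
same type and view. By Lemma~\ref{lem:wires}(1), $\phi_C$ maps families
onto families.

\smallpar{Nets}
A \emph{net} is an expression of the form $J(\cdots)$ with some designated
disjoint subexpressions, its \emph{slots}. Each slot contains a padded
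expression, lies directly below a copy of $J$ of its own, and has only
proper ancestors with label $\gate$ or $\row$. We regard an excursion on a
slot as a single step. A false slot $h$ of a false net $\alpha$ is
\emph{critical} if its context $C$ is critical. Then $C\in\cG$, and we
write $\phi^\alpha_h$ for $\phi_C$.

A walk is \emph{normal} if all its calls on false slots are wires. Every
walk can be normalized: double the copy of $J$ above each slot, apply
Lemma~\ref{lem:wires}(2), and contract $JJ$ to $J$. This replaces each call
by a nonempty sequence of calls on the same slot, and it keeps the calls
that are wires. For each wire of a false net we fix a \emph{route}, which
is a normal walk that realizes it, has the least number of calls on false
slots, and repeats no configuration.

\begin{lemma}\label{lem:routes}
Let $z=(p,q)$ be a wire of a false net $\alpha$, and let $h\neq h'$ be
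critical slots.
\begin{enumerate}
\item[$(1)$] Every walk that realizes $z$ calls $h'$, and not all these
calls lie between two calls on $h$. The route of $z$ calls every critical
slot $h$ exactly once, with the wire $\phi^\alpha_h(z)$.
\item[$(2)$] The route calls $h$ before $h'$ if and only if some walk leads
from $p$ to $\phi^\alpha_h(p)$ at $h$ without calling $h'$, and also if and
only if some walk leads from $\phi^\alpha_{h'}(q)$ at $h'$ to $q$ without
calling $h$.
\item[$(3)$] The order in which the route calls the critical slots depends
only on the family of $z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Normalize the walk. By Lemma~\ref{lem:wires}(3) it calls every critical
slot, and its part from the first to the last call on $h$ can be replaced
by the one call $\phi^\alpha_h(z)$. The result still calls $h'$.

(2) If the route calls $h$ first, then parts of it are such walks.
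Otherwise such a walk could be completed by a part of the route to a walk
that realizes $z$ and misses $h'$, or $h$, respectively.

(3) Say that an entry of the family is \emph{good} if some walk leads from
it to an entry of the same height at $h$, calling neither $h$ nor $h'$. An
exit is good if some walk leads to it from an exit of the same height at
$h'$, calling neither slot. For a wire of $\alpha$ the signal of the same
height must be the image under $\phi^\alpha_h$ or $\phi^\alpha_{h'}$. So,
by~(2), its entry is good if and only if its route calls $h$ before $h'$,
if and only if its exit is good. Goodness is not affected when the content
of $h$ is replaced by a padded false expression of the same type. Now take
any wire in the family, of some expression $t$. If $C$ is the context of
$h$, then putting $C^{-1}(t)$ into $h$ is such a replacement, and it makes
the net equivalent to~$t$. Hence the entry of this wire is good if and only
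if its exit is. Since the family is connected, goodness is constant on it.
\end{proof}

Two wires $(p,q)$ and $(p',q')$ of $t$ are \emph{linked} if $(p,q')$ and
$(p',q)$ are both in $\beta(t)$. In particular, wires with a common entry
or exit are linked. A collection of wires is \emph{independent} if no two
of its members are linked; so it has no repetitions.

\begin{lemma}\label{lem:independent}
For independent wires of a false net, the calls of all their routes on any
one false slot are independent.
\end{lemma}

\begin{proof}
If calls of two routes are linked, then we can exchange the continuations
of these routes, and so their wires are linked. If two calls of one route
are linked, then the part from the first to the second can be replaced by
at most one call, by Lemma~\ref{lem:wires}(2).
\end{proof}

We say that an expression $f$ \emph{matches} a family $K$ with view
$\theta$ if $\beta_\theta(f)$ contains a bijection from the entries to the
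exits of $K$. The next lemma rests on the fact that a wire traverses a
disjunction depth-first, from left to right or from right to left.

\begin{lemma}\label{lem:or}
Let $e$ be padded and false.
\begin{enumerate}
\item[$(1)$] Every entry and every exit of a family of type $\tau(e)$
belongs to exactly one wire of $e$. The set of wires of $e$ is a union of
two independent sets.
\item[$(2)$] For every padded true $f$ with $\tau(e)\leq\tau(f)$ there is a
padded true $f^*$ with $\tau(e)\leq\tau(f^*)$ and the following properties.
If $f$ matches a family, then all wires of $e$ in that family are realized
on $f^*$. If $\theta\in\Theta_J$ and
$\beta_\theta(e)\subseteq\beta_\theta(f)$, then
$\beta_\theta(e)\subseteq\beta_\theta(f^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a disjunction with unit $e$. Let
$t\circ t'=J(J(t)\vee J(t'))$. Let $C_2$ be the inverse of $e\circ\Box$ in
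$\cG$, and $C_1$ that of $\Box\circ C_2(e)$. Then $C_1(e)\equiv e$. So the
net $O(t,t')=C_1(t)\circ C_2(t')$ satisfies
$O(e,\Box)\equiv J\equiv O(\Box,e)$. For padded false contents of type
$\tau(e)$ both slots are critical. By the proof of
Lemma~\ref{lem:routes}(3), their order on a route depends only on the
family, and not on the contents. We consider the families that call the
left slot first; the others are symmetric.

(1) Let $(p,q)$ be a wire of some $t$ in such a family. Its route in
$O(t,e)\equiv t$ leads from $p$ at the root to $p$ at the left slot. Its
route in $O(e,t)$ leads from $q$ at the right slot to $q$ at the root.
These two walks make no calls, so they do not depend on the contents. By
comparing heights, the route in $O(e,t)$ calls the left slot with entry
$p$. Thus $p$, and dually $q$, belongs to a wire of $e$. If $(p,q)$ is a
wire of $e$, then its route in $O(e,e)$ moreover leads without calls from
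$q$ at the left slot to $p$ at the right slot.

Now let $(p,q)$ and $(p',q')$ be linked wires of $e$ that both call the
left slot first. Using $(p,q')$ on $e$ we obtain $p\dn p'$ in $O(e,\Box)$
and $q\up q'$ in $O(\Box,e)$. By symmetry the wires are equal. This gives
the uniqueness and the two independent sets.

(2) Let $f^*=O(f,O(f,\dots O(f,f)\cdots))$ with $(|Q|+1)!$ copies of $f$.
The same tree with $e$ instead of $f$ is equivalent to $e$, and each copy
of $e$ in it has a context equivalent to $J$. By monotonicity this gives
the claims about $\tau$ and $\beta_\theta$. The three kinds of walks found
in~(1) allow a traversal of $f^*$ from left to right. If $f$ matches the
family, then crossing one copy of $f$ and moving to the next permutes the
entries of the family. The order of this permutation divides the number of
copies. Hence the traversal that starts in $p$ ends in the exit $q$ for
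which $(p,q)$ is a wire of $e$.
\end{proof}

\section{Gadgets}\label{sec:gadgets}

We will prove Proposition~\ref{prop:key} by induction on the height of the
view, which is always taken in $\Theta_J$. A \emph{gadget of level} $H$ is
a pair $(t_0,t_1)$ of a padded false and a padded true expression such that
$\tau(t_0)\leq\tau(t_1)$, and $\beta_\theta(t_0)\subseteq\beta_\theta(t_1)$
for all $\theta\in\Theta_J$ of height less than $H$. A wire of $t_0$ is
\emph{special} if its view has height $H$ and its family contains a wire of
$t_0$ that is not realized on $t_1$. Let $N_\theta$ be the maximal number
of independent special wires with view $\theta$. The \emph{cost} of the
gadget is $N=\sum_\theta N_\theta$.

\begin{lemma}\label{lem:cost}
If there is a gadget of level $H$, then there is one of cost $0$.
\end{lemma}

This lemma implies Proposition~\ref{prop:key}. Applying $J$ to the given
expressions we obtain a gadget of level~$0$. A gadget of level $H$ and cost
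$0$ has level $H+1$, by Lemma~\ref{lem:wires}(2) and monotonicity. So we
eventually obtain the inclusion for all views in $\Theta_J$. Since
$t_0\equiv J(t_0)$ and $t_1\equiv J(t_1)$, it then holds for all views.

For the proof of Lemma~\ref{lem:cost} we fix a gadget $(t_0,t_1)$ of level
$H$ and minimal cost~$N$. From now on every slot of a net contains $t_0$ or
$t_1$. To \emph{raise} a slot is to replace $t_0$ by $t_1$, and
$\alpha\leq\alpha'$ means that $\alpha'$ is obtained from $\alpha$ by
raising some slots. A walk in $\alpha$ \emph{survives} in $\alpha'$ if the
pairs of its excursions on these slots are realized on $t_1$. By
monotonicity it is then also a walk in $\alpha'$. A false slot of $\alpha$
is \emph{live} if it is critical in some false net $\alpha'\geq\alpha$.

\begin{lemma}\label{lem:raise}
Let $\alpha\leq\alpha'$ be false nets with the same root view
$\theta\in\Theta_J$.
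\begin{enumerate}
\item[$(1)$] Let $h$ be critical in both. Then the nets have the same type,
and $h$ has the same view in both. If a walk in $\alpha$ from an entry $p$
to $\phi^\alpha_h(p)$ at $h$, without calls on $h$, survives in $\alpha'$,
then $\phi^{\alpha'}_h(p)=\phi^\alpha_h(p)$. The same holds for exits.
\item[$(2)$] The view of a live slot has at most the height of $\theta$.
\item[$(3)$] Let $\theta$ have height $H$ and let $h$ be live in $\alpha$.
A normal walk without special calls on $h$ survives when $h$ is raised. If
$h$ admits a special call in $\alpha$ and is live in $\alpha'$, then it has
the same view in both nets.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The two contexts of $h$ induce automorphisms of $B_J$ and of
$\Theta_J$ that are pointwise comparable, and hence equal. The surviving
walk shows that $\phi^{\alpha'}_h(p)\geq\phi^\alpha_h(p)$, and both entries
have the height of $p$.

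(2) The view is below the image of $\theta$ under an automorphism.

(3) By~(2), blind pairs and wires that are not special are realized on
$t_1$, and a view of height $H$ cannot increase.
\end{proof}

\section{Lanes}\label{sec:lanes}

We now construct nets that consist of one gate with a long periodic list of
rows, and we study the passes that the automaton makes over that list.

\smallpar{The nets}
Let $a$ be the context $\row(J(t_0),\dots,J(t_0),\Box)$, with slots
$y,x_0,\dots,x_k$, and let $b$ be $a$ with $y$ raised. Choose a word $u$
over $\{a,b\}$ that contains $a$ and is, modulo $\equiv$, an idempotent of
the minimal ideal of the semigroup generated by $a$ and $b$. We designate
one occurrence of $a$ in $u$. Let $u'$ be $u$ with that occurrence changed
into $b$. Let $V$ be the number of configurations in $u$. Since
$u\,(u')^{20V}u$ lies in a group with identity $u$, it has a positive power
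$r$ with $r\equiv u$.

Let $n$ be large. For $j\in[1,k+1]$ we define the false net
\[
Z_j = J\bigl(\gate(J(w_1),\dots,J(w_k),\;(r\,(u\,r)^n)(\nil))\bigr),
\]
where the slots $w_1,\dots,w_{j-1}$ contain $t_1$ and the others contain
$t_0$. The displayed factors $u$ and $r$ are called \emph{blocks}, and the
$n$ blocks $u$ are called \emph{sites}. ``Bounded'' will mean bounded
independently of $n$.

Fix a column $j\in[1,k]$ and a root view $\theta$ of height $H$. We write
$w$ for the slot $w_j$, and $x$ and $y$ for the slots $x_j$ and $y$ of the
designated row of $u$. The slot $x$ of the $i$-th site is denoted $x^i$.
We use the following nets.
\[
\begin{array}{l|l|l}
\text{net} & \text{slots raised in } Z_j & \text{value}\\ \hline
Z & \text{none} & \text{false}\\
W=Z_{j+1} & w & \text{false, and every $x^i$ is critical}\\
T_i & x^i & \text{false, and $w$ is critical}\\
T_{i,i'} & x^i,\ x^{i'} & \text{false, and $w$ is critical}\\
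Y_i & w,\ x^i & \text{true}
\end{array}
\]
Since all blocks are equivalent to the idempotent $u$, the nets $T_i$ and
$Y_i$, the context of $w$ in $T_i$, and the context of $x^i$ in $W$ do not
depend on $i$, up to equivalence. In the false nets, every false slot $w$,
$x$, or $y$ is live: raise an $x$, the $y$ of the same row, or the $x_0$ of
the same row, respectively.

The critical slots of $Z$ are called \emph{anchors}. They are the slots
$x_0,\dots,x_k$ of the rows $b$, and the slots $x_1,\dots,x_{j-1}$ of all
rows. They are critical in all the above false nets. So every route calls
each anchor once, and these calls divide it into \emph{gaps}, which we
number consecutively.

\smallpar{The periodic graph}
The \emph{region} of $Z$ or $W$ extends from the first to the last site.
The net $T_i$ has two regions, spanned by the sites above and by those
below site $i$. By idempotency, all blocks of a region have the same view
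at the root and the same type at the hole. The \emph{graph} of the region
has as vertices the configurations in one site, where those on its upper
edge are identified with those on its lower edge. Its edges are the moves
and the excursions on slots. A walk within the region projects to this
graph, after replacing the blocks $r$ by $u$. Conversely, a walk in the
graph can be lifted to the region as long as it does not run off its ends.
By monotonicity, the graph of $Z$ is a subgraph of those of $W$ and of the
regions of $T_i$.

A closed walk in the graph has a \emph{displacement}, which is the number
of blocks by which its lift moves down. A \emph{lane} is a strongly
connected component that contains a closed walk of nonzero displacement.

\begin{lemma}\label{lem:travel}
Let a lane contain a closed walk of positive displacement. Take two
configurations in the region, each in a site or on the border of a block,
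that project into the lane. If the second is more than a bounded distance
below the first, and both are more than a bounded distance from the ends of
the region, then there is a walk from the first to the second that stays
within bounded distance of the blocks between them. The same holds upwards
for negative displacement.
\end{lemma}

\begin{proof}
Repeat the closed walk indefinitely in $uuu\cdots$, and consider for each
border the last time it is crossed. Two of these crossings have the same
state, and the walk between them stays below the first border. Since
$u^m\equiv u$, there is a walk from that state on one border to the same
state on the next. This vertex is in the lane. Walk to it, repeat the step
as often as needed, and walk to the target.
\end{proof}

A lane is \emph{busy} if it contains
\begin{enumerate}
\item[(B1)] a call on an anchor that is a wire, or
\item[(B2)] a closed walk of nonzero displacement that makes a special call
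on $x$ and of which all excursions on $y$ are realized on $t_1$.
\end{enumerate}
A lane is \emph{idle} if it contains a special call on $x$ and is not busy.
Intuitively, a lane with property (B2) does not notice the difference
between $u$ and $u'$, and therefore also meets anchors. The next lemma says
that a route cannot use a busy lane for a long time without calling an
anchor.

\begin{lemma}\label{lem:idle}
Consider a route in $Z$, $W$, or $T_i$. Apart from a bounded number of
sites, all its calls on slots $x$ of sites lie in lanes. For each of its
gaps, apart from a bounded number of sites, all special calls of that gap
on slots $x$ of sites lie in idle lanes.
\end{lemma}

\begin{proof}
A route repeats no configuration, and so it has a bounded number of stays
in regions. Hence it suffices to consider one edge $e$ of the graph, a call
on $x$, that is used at very many sites during one stay. The walk between
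two of these uses projects to a closed walk of nonzero displacement. So $e$
lies in a lane.

Now suppose that these uses lie in one gap, and that the lane is busy. The
gap is delimited by calls on at most two anchors. Choose two uses of $e$ at
sites far apart, such that the blocks between them are far from these
anchors and from the ends of the region. We claim that the walk from the
earlier to the later use can be replaced by one that stays close to these
blocks and calls some anchor~$h$. The lane contains a closed walk in the
required direction. So in case~(B1) the claim follows by applying
Lemma~\ref{lem:travel} twice.

In case~(B2) we may assume that the closed walk has length at most $3V$.
Since $r$ is obtained from a power of $u$ by raising slots $y$, the
repetitions of this walk survive in the actual list, read as a word over
$u$ and $u'$. Let them cross a block $r$ halfway between the two sites.
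Then they call $x$ in one of the $20V$ consecutive copies of $u'$. That
slot is an anchor, and the call is a wire by Lemma~\ref{lem:raise}(3).
Lemma~\ref{lem:travel} connects this crossing to the two uses of $e$, which
proves the claim.

The new walk calls $h$ inside the gap, and also at its original place. The
only call on one of the two delimiting anchors lies in between. That
contradicts Lemma~\ref{lem:routes}(1).
\end{proof}

Let $D_{j,\theta}$ be the number of special calls on $x$, as edges of the
graphs, that lie in an idle lane of $Z$ or of $W$. The next lemma is the
only place where we use that the slot $y$ is shared by all columns.

\begin{lemma}\label{lem:few}
$\sum_{j=1}^k\sum_\theta D_{j,\theta}\leq 4N$.
\end{lemma}

\begin{proof}
We first show that a lane of $W$, and hence one of $Z$, contains at most
two special calls on $x$. Each such call $e$ is the image of a unique wire
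$z$ of~$W$, and the route of $z$ makes the call $e$ at every site. By
idempotency and Lemma~\ref{lem:routes}(2), the order of its calls on $x^i$
and $x^{i'}$ is the same for all $i<i'$. So it visits the sites downwards
or upwards, and the lane of $e$ has a closed walk in that direction.
Suppose that $e$ and $e'$ lie in one lane and that their wires $z$ and $z'$
both go downwards, say. Choose sites $i_1<\dots<i_5$ far apart. Follow the
route of $z$ to $e$ at site $i_1$, the lane to $e'$ at $i_2$, the route of
$z'$ to $e'$ at $i_4$, the lane to $e$ at $i_5$, and the route of $z$ to
its end. This walk realizes $z$, and its only call on $x^{i_3}$ is $e'$. By
Lemma~\ref{lem:wires}(3), $e'=e$.

Every idle lane contains a special call on $y$. To see this, take a closed
walk of nonzero displacement through its special call on $x$, normalize it,
and use that (B2) fails.

Now fix $\theta$, and choose such a call on $y$ in each idle lane of $Z_j$
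with respect to column~$j$, for all $j\in[1,k]$. These calls are
independent. In fact, suppose that two of them, chosen for $j\leq j'$, are
linked. Then they lie in the same lane of $Z_{j'}$, which is impossible for
$j=j'$. For $j<j'$ that lane contains a special call on the slot $x_j$ of
the designated row. Since that slot is an anchor of $Z_{j'}$, the lane is
busy, a contradiction. The same argument applies to the idle lanes of
$Z_{j+1}$ with respect to column $j$.

The slot $y$ of a site is critical in the net obtained from $Z_{k+1}$ by
raising the $x_0$ of the same row. Let $\gamma$ be the permutation of
$\Theta_J$ induced by its context. By Lemma~\ref{lem:raise}(3) all the
chosen calls have view $\gamma(\theta)$. So there are at most
$2N_{\gamma(\theta)}$ idle lanes altogether, and
$\sum_j D_{j,\theta}\leq 4N_{\gamma(\theta)}$. Now sum over $\theta$.
\end{proof}

\section{Counting Wires}\label{sec:count}

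In this section we show that every column needs many idle lanes:
\begin{equation}\label{eq:goal}
\sum_\theta D_{j,\theta}\;\geq\; N/36 \qquad\text{for every } j\in[1,k].
\end{equation}
With Lemma~\ref{lem:few} this gives $145N/36\leq 4N$. Hence $N=0$, which
proves Lemma~\ref{lem:cost}.

Fix $j$ and apply Lemma~\ref{lem:or}(2) to $e=Z$ and $f=Y_i$. For root
views of height less than $H$ all walks in $Z$ survive in $Y_i$, by
Lemma~\ref{lem:raise}(2). So $(Z,f^*)$ is a gadget of level $H$, and its
cost is at least $N$. Thus we can choose for every view $\theta$ of height
$H$ an independent set $\cW_\theta$ of wires of $Z$ with that view, such
that $\sum_\theta|\cW_\theta|\geq N$ and
\begin{equation}\label{eq:nomatch}
\text{no $Y_i$ matches the family of a wire in $\cW_\theta$.}
\end{equation}
Fix $\theta$. By a $K$-route we mean the route of a wire in the family
$K$. By Lemma~\ref{lem:or}(1), each of our false nets has exactly one
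$K$-route from each entry of $K$, and exactly one to each exit. If $K$ is
the family of a wire in $\cW_\theta$, then the calls of the $K$-routes of
$W$ on $x^i$ are special. Indeed, they belong to one family, and otherwise
all these routes would survive in $Y_i$, contradicting~(\ref{eq:nomatch}).

We first show that $w$ takes the place of $x^i$ when we go from $W$ to
$T_i$.

\begin{lemma}\label{lem:exchange}
Let $z\in\cW_\theta$ have family $K$, and let its route make at most one
special call on $w$ and at most one on $x^i$. Then the $K$-routes of $Z$,
$W$, and $T_i$ call the anchors in the same order. Moreover, the gap in
which those of $W$ call $x^i$ has the same number as the gap in which those
of $T_i$ call $w$.
\end{lemma}

\begin{proof}
Let the route of $z$ call the anchor $h$ before the anchor $h'$. Its part
before $h$ or its part after $h'$ survives in $W$. By
Lemmas~\ref{lem:raise}(1) and~\ref{lem:routes}, the $K$-routes of $W$ call
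$h$ before $h'$. Similarly, for every anchor $h$ the part before or the
part after $h$ survives, and so $\phi^W_h(K)=\phi^Z_h(K)$. The same holds
for $T_i$. Thus the $K$-routes of $W$ and those of $T_i$ make the same set
of calls on $h$.

Suppose that $h$ precedes $x^i$ in $W$ whereas $w$ precedes $h$ in $T_i$.
Follow each $K$-route of $W$ up to its call on $h$, and continue with the
$K$-route of $T_i$ that makes the same call. The first part does not call
$x^i$ and the second does not call~$w$, so both survive in $Y_i$. Then
$Y_i$ matches $K$, contradicting~(\ref{eq:nomatch}). If $x^i$ precedes $h$
in $W$ and $h$ precedes $w$ in $T_i$, we start in $T_i$ and continue
in~$W$.
\end{proof}

The gap of a route of $T_i$ that contains the call on $w$ is called its
\emph{bridge}. We now fix two sites $i$ and $i'$ with the following
properties.
\begin{enumerate}
\item[(S1)] Every route of $Z$ makes the same set of special calls on $x^i$
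as on $x^{i'}$, and these calls lie in lanes.
\item[(S2)] All special calls of bridges of $T_i$ on $x^{i'}$, and of
bridges of $T_{i'}$ on $x^i$, lie in idle lanes.
\item[(S3)] The number of sites between $i$ and $i'$ exceeds the bound of
Lemma~\ref{lem:idle}.
\end{enumerate}
Such sites exist if $n$ is large. The number of routes of a net is bounded.
So, by Lemma~\ref{lem:idle} and the pigeonhole principle, $\Omega(n^2)$
pairs of sites satisfy (S1), whereas only $O(n)$ pairs violate (S2) or
(S3).

For $z\in\cW_\theta$ let $\mu(z)$ be the number of special calls of its
route on $x^i$, which equals that on $x^{i'}$, and let $\nu(z)$ be the
number of its special calls on $w$. We call $z$ \emph{compact} if, for its
family $K$, the $K$-routes of $W$ call $x^i$ and $x^{i'}$ in the same gap.

\begin{lemma}\label{lem:compact}
At most $D_{j,\theta}$ wires in $\cW_\theta$ are compact. If $\mu(z)=0$,
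then $z$ is compact.
\end{lemma}

\begin{proof}
Let $K$ be the family of a compact wire. Each $K$-route of $W$ makes its
special call on $x$ at all sites between $i$ and $i'$ within one gap,
because it visits the sites monotonically. By (S3) this call lies in an
idle lane. Different wires of $W$ make different calls, and $K$ contains as
many wires of $W$ as of~$Z$. This proves the first statement.

Let $\mu(z)=0$. Then the route of $z$ survives in $T_i$. By
Lemma~\ref{lem:raise}(1) for some anchor, and Lemma~\ref{lem:wires}(1), $z$
is also a wire of $T_i$. If the route makes a special call on $w$, then $w$
has the same view in $Z$ and $T_i$, and by Lemma~\ref{lem:wires}(3) all its
calls on $w$ can be contracted to one. So $\nu(z)\leq 1$, and
Lemma~\ref{lem:exchange} applies to both $i$ and $i'$. Consider the
excursions of the route on $w$ that are calls in $T_i$. By
Lemma~\ref{lem:routes} they lie in one gap, which has the number of the
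bridge of $z$ in $T_i$. The same holds for $T_{i'}$, in which $w$ has the
same view. Hence the two bridges have the same number, and $z$ is compact.
\end{proof}

If $z$ is not compact, then the automaton visits $w$ at different moments
in $T_i$ and $T_{i'}$. It must then make sure that it is not in $T_{i,i'}$,
and that costs an additional call.

\begin{lemma}\label{lem:bridge}
Let $z\in\cW_\theta$ be not compact, with $\mu(z)=1$ and $\nu(z)\leq 1$.
Then there is a wire $z^*$ of $T_i$ or $T_{i'}$ that has the entry or the
exit of $z$, and of which the bridge makes a special call on $x^{i'}$ or
$x^i$, respectively.
\end{lemma}

\begin{proof}
Let $z=(p,q)$ have family $K$. Let the $K$-routes of $W$ call $x^i$ in gap
$g$ and $x^{i'}$ in gap $g'$. By symmetry we may assume that $g<g'$.

We claim that the route of $z$ makes its special call on $x^i$ in gap $g$.
Consider a gap of that route without a special call on $w$. It lies in an
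initial or a final part of the route that survives in $W$. By
Lemma~\ref{lem:raise}(1) it can be substituted for the corresponding gap of
a $K$-route of $W$. If its number is not $g$, then it does not call $x^i$,
by Lemma~\ref{lem:routes}(1). If its number is $g$, then it calls $x^i$,
and its first such call is special by Lemma~\ref{lem:wires}(3). Since at
most one gap has a special call on $w$, the claim follows. Similarly, the
special call on $x^{i'}$ is made in gap~$g'$.

Let $h$ be the anchor at the end of gap $g$. Suppose first that the
$K$-routes of $T_{i,i'}$ call $h$ before $w$. Let $z^*$ be the wire of
$T_i$ with entry $p$. By Lemma~\ref{lem:exchange} its bridge is gap $g$.
The part of the route of $z$ before gap $g$ survives in $T_i$ and
in~$T_{i,i'}$. By Lemma~\ref{lem:raise}(1) it can be continued with the
bridge of $z^*$, and by Lemma~\ref{lem:routes}(1) it does not call $w$ in
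$T_i$. If the bridge made no special call on $x^{i'}$, then we would obtain
a walk in $T_{i,i'}$ from $p$ to $\phi^{T_i}_w(p)$ that calls neither $w$
nor $h$. By Lemmas~\ref{lem:raise}(1) and~\ref{lem:routes}(2), $w$ would
precede $h$ in $T_{i,i'}$, a contradiction.

If the $K$-routes of $T_{i,i'}$ call $w$ before $h$, we argue dually with
the wire $z^*$ of $T_{i'}$ that has exit $q$. Its bridge is gap $g'$, and
it can be continued with the part of the route of $z$ after that gap. If
the bridge made no special call on $x^i$, this would give a walk in
$T_{i,i'}$ from $w$ to $q$ which shows that $h$ precedes $w$.
\end{proof}

It remains to count. Let $M=|\cW_\theta|$ and $D=D_{j,\theta}$. Let
$c_x=N_{\theta'}$ and $c_w=N_{\theta''}$, where $\theta'$ is the view of
$x^i$ in $W$ and $\theta''$ that of $w$ in $T_i$. By
Lemmas~\ref{lem:independent} and~\ref{lem:raise}(3),
\[
\sum_{z\in\cW_\theta}\mu(z)\leq c_x \qquad\text{and}\qquad
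\sum_{z\in\cW_\theta}\nu(z)\leq c_w .
\]
Every wire in $\cW_\theta$ is of at least one of the following four kinds.
\begin{enumerate}
\item[(1)] It is compact. There are at most $D$ of these.
\item[(2)] It has $\nu(z)\geq 2$. There are at most $c_w/2$ of these.
\item[(3)] It has $\mu(z)\geq 2$. By Lemma~\ref{lem:compact} at least $M-D$
wires have $\mu(z)\geq 1$, and so there are at most $c_x-M+D$ of these.
\item[(4)] It satisfies the conditions of Lemma~\ref{lem:bridge}.
\end{enumerate}
We divide the wires of kind~(4) into eight classes, according to whether
$z^*$ is a wire of $T_i$ or $T_{i'}$, whether it has the entry or the exit
of $z$, and to which of the two independent sets of Lemma~\ref{lem:or}(1)
it belongs. Within a class the wires $z^*$ are distinct and independent. So
the special calls of their bridges given by Lemma~\ref{lem:bridge} are
independent, and by (S2) they lie in idle lanes.

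On the same slot the routes of $\cW_\theta$ make at least $M-D$ independent
special calls. By (S1) these lie in lanes of $Z$, and so at least $M-2D$ of
them lie in busy lanes. Such a call also lies in a busy lane of each region
of $T_i$ and $T_{i'}$. It is therefore not linked to a call in an idle
lane of that region, since linked calls in lanes lie in the same lane.
Hence the calls of the bridges of one class, together with these calls in
busy lanes, are independent. By Lemma~\ref{lem:raise}(3) they all have view
$\theta'$. So each class has at most $c_x-M+2D$ elements.

Altogether
\[
M\;\leq\; D+\tfrac12\,c_w+(c_x-M+D)+8\,(c_x-M+2D),
\]
i.e., $10M\leq \tfrac12\,c_w+9c_x+18D$. We sum this over all views $\theta$
of height $H$. The mappings $\theta\mapsto\theta'$ and
$\theta\mapsto\theta''$ permute these views, so $c_x$ and $c_w$ both sum
to~$N$, whereas $M$ sums to at least $N$. Thus
$N/2\leq 18\sum_\theta D_{j,\theta}$, which is~(\ref{eq:goal}). This ends
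the proof of Lemma~\ref{lem:cost}, and hence of Proposition~\ref{prop:key}
and Theorems~\ref{thm:complement} and~\ref{thm:hierarchy}.

\section{Conclusion}

We have shown that the complement of a tree-walking language need not be
accepted with any number of visible pebbles, and that the negation
hierarchy of monadic transitive closure logic on trees is infinite. All
levels of that hierarchy consist of regular tree languages. So,
by~\cite{EHS}, they are all accepted by deterministic automata with
invisible pebbles only.

We have not tried to minimize the number $k=145$ of columns. It would be
interesting to know for which gates falsity can be verified with visible
pebbles. In particular, our proof uses gates with arbitrarily many rows,
and we do not know whether a gate of fixed size suffices.

Our method concerns automata with one head, which correspond to monadic
transitive closure. With an unrestricted number of heads complementation is
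possible, by~\cite{Imm,Sze} and~\cite{EH}. We do not know whether pebble
tree automata with a fixed number $m\geq 2$ of heads are closed under
complement.

\end{document}
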